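\documentclass{article}
\usepackage{amsthm,amssymb,amsmath}

\title{Constructing faithful integral representations of Artin groups of XXL type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\Z{{\bf Z}}
\def\R{{\bf R}}
\def\SL{{\rm SL}}
\def\GL{{\rm GL}}
\def\tr{{\rm tr}}
\def\Stab{{\rm Stab}}
\def\Sal{{\rm Sal}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\maketitle

\begin{abstract}
We prove that every Artin group whose labels are all at least five is isomorphic to a subgroup of $\SL(n,\Z)$ for some $n$.
\end{abstract}

\section{Introduction.}

Let $S$ be a finite set, with a label $m_{st}=m_{ts}\in\{2,3,\dots,\infty\}$ for each pair of distinct elements. The associated {\em Artin group} is
$$A=\langle\, S \mid \underbrace{sts\cdots}_{m_{st}}=\underbrace{tst\cdots}_{m_{st}} \ \hbox{ whenever } m_{st}<\infty\,\rangle .$$
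Following Haettel \cite{Ha}, one says that $A$ has {\em XXL type} if every label is at least $5$.

It is a long-standing question whether Artin groups are linear (see \cite{Ch}). Those of spherical type are linear, by work of Bigelow \cite{Bi}, Krammer \cite{Kr}, Cohen--Wales \cite{CW} and Digne \cite{Di}. The right-angled ones are linear over $\Z$ \cite{DJ,HsW}. Much less is known when the labels are large. The closest result we know of is due to Jankiewicz \cite{Ja}, who proved residual finiteness for a family of two-dimensional Artin groups that includes the three-generator groups of XXL type.\footnote{A remark in \cite{RK} describes the commutator subgroups of some three-generator Artin groups as simple. This cannot hold in XXL type, where the commutator subgroup maps onto a subgroup of finite index in an infinite Coxeter group.} We know of no earlier proof of linearity, over any field, for a group of XXL type with three generators joined pairwise by finite labels.

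We shall prove:

\begin{theorem}\label{main}
Every Artin group of XXL type has a faithful representation into $\SL(n,\Z)$ for some $n$.
\end{theorem}

In particular these groups are virtually residually $p$ for every prime $p$. They also give examples of {\em thin} groups, that is, Zariski dense subgroups of infinite index in lattices.

\begin{corollary}\label{thin}
Suppose that $A$ has XXL type, at least three generators and at least one finite label. Then a subgroup of finite index in $A$ is a thin subgroup of an arithmetic lattice in a semisimple Lie group.
\end{corollary}

One step of the proof resembles the work of Ballas and Long \cite{BL} on the figure-eight knot group. They take an algebraic family of representations which becomes integral at special values of the parameter, and use convexity to prove faithfulness on a whole real interval. The integral values are then faithful as well. By contrast, the degree argument of Shalen \cite{Sh} for amalgams gives faithfulness only at transcendental values (see \cite{DT,Wi} for recent work in that direction).

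Our family $\rho_u$ has entries in $\Z[u]$, and we control it for every real $u\geq 6$. The convexity argument differs from the open and closed argument of \cite{BL}: it is a form of the positivity argument of Tits and Vinberg \cite{Vi} for reflection groups. Convexity was used by Danciger, Gu\'eritaud and Kassel \cite{DGK} to show that free products of $\Z$-linear groups are $\Z$-linear. The idea of attaching a reflection to each wall is familiar from \cite{DJ,HW1}. Our input to the family is a supply of virtual retractions of $A$, whose construction is modelled on the completions of Stallings \cite{St} and Haglund--Wise \cite{HW1}.

The family $\rho_u$ is constructed in \S\ref{construction} and the convexity estimate is proved in \S\ref{convexity}. Neither section mentions Artin groups. In \S\ref{complex} we find convex trees which cut up the Davis complex, and in \S\ref{retractions} we build the retractions. Theorem \ref{main} is proved in \S\ref{faithful} and Corollary \ref{thin} in \S\ref{zariski}.

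\section{Constructing $\rho_u$.}\label{construction}

A representation is {\em integral} if it acts on a finitely generated free abelian group. We say that a group has {\em property (U)} if it has an integral representation in which no non-trivial element has unipotent image. Such a representation is faithful. Finitely generated free groups have property (U), since they embed in $\SL(2,\Z)$ as Schottky groups, and the property passes to direct products.

A subgroup of $G$ is a {\em virtual retract} if it is a retract of a subgroup of finite index. It is then a virtual retract of every intermediate subgroup.

A {\em coefficient} of $G$ is a function $g\mapsto \xi(gx)$, where $V$ is an integral representation, $x\in V$ and $\xi\in V^*$. Coefficients are preserved by sums, products, the substitution $g\mapsto g^{-1}$, and composition with homomorphisms. By inducing, a coefficient of a subgroup of finite index extends by zero to a coefficient of $G$.

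\begin{lemma}\label{coefficient}
Let $C\leq H\leq G$, where $C$ and $H$ are virtual retracts of $G$ and $H$ has property (U). Then:
\begin{enumerate}
\item $G$ has an integral representation in which no non-trivial element of $H$ is unipotent.
\item $G$ has a coefficient $f\geq 0$ which is left and right $C$-invariant, vanishes on $C$, and is positive on $H-C$.
\end{enumerate}
\end{lemma}

\noindent{\bf Proof.} Compose the given representation of $H$ with a virtual retraction onto $H$, and induce to $G$. The result $\sigma$ contains the given representation as a summand on restriction to $H$. This proves (1).

Let $d$ be the degree of $\sigma$, and let $r:G'\to C$ be a retraction from a subgroup of finite index. Put $f=1$ outside $G'$, and for $g\in G'$ put
$$f(g)=\sum_{k=1}^d \Big(\tr\big(\sigma(g^{-1}r(g))^k\big)-d\Big)^2 .$$
This is a coefficient. Multiplying $g$ on either side by an element of $C$ does not change the conjugacy class of $g^{-1}r(g)$, so $f$ is bi-invariant. It vanishes at $g\in G'$ exactly when $\sigma(g^{-1}r(g))$ is unipotent. For $g\in H$ this means $g=r(g)$. \qed

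\medskip
A {\em wall system} for $G$ consists of two $G$-sets, $\Omega$ and $\cal H$. Each {\em wall} $h\in\cal H$ is equivariantly assigned a partition of $\Omega$ into two non-empty half-spaces. We require that any two points are separated by finitely many walls, and that the set $I$ of $G$-orbits in $\cal H$ is finite. The orbit of a wall is its {\em type}. Two distinct walls are {\em nested} if a half-space of one is properly contained in a half-space of the other. Otherwise they {\em cross}.

For each $i\in I$ choose a wall $h^i$ of type $i$ and a coefficient $f_i\geq 0$ which is bi-invariant under $\Stab(h^i)$ and has $f_i(1)=0$. For $i\neq j$ choose $\epsilon_{ij}\in\{0,1\}$. These choices define a $G$-invariant function on pairs of walls:
\begin{equation}\label{kernel}
K(gh^i,g'h^j)=\begin{cases} f_i(g^{-1}g') & \hbox{if } i=j,\\ \epsilon_{ij} & \hbox{if } i\neq j.\end{cases}
\end{equation}
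We call $K$ {\em admissible} if the following conditions hold.
\begin{itemize}
\item[(K1)] If $h$ and $h'$ cross, then their types differ and $K(h,h')=0$.
\item[(K2)] If $h\neq h'$ have the same type, then there is a chain of walls $h=h_0,h_1,\dots,h_k=h'$, bounding strictly increasing half-spaces, with $K(h_{l+1},h_l)>0$ for every $l$.
\end{itemize}

The function $K$ has finite rank, in the following sense. Let $V_i$ be the $\Z$-span of the right translates of $f_i$, which is an integral representation. To the wall $gh^i$ associate the vector $\gamma\mapsto f_i(\gamma g)$ in $V_i$, and the functional on $V_i$ given by evaluation at $g^{-1}$. Both are well defined by bi-invariance. Sum over $i$ and add a trivial summand to account for the $\epsilon_{ij}$. We obtain an integral representation $V$ and equivariant families $x_h\in V$, $\xi_h\in V^*$ with
$$K(h,h')=\xi_h(x_{h'}).$$

Let $\rho$ be the action of $G$ on $U=V\oplus\Z^I\oplus\Z$, trivial on the last two summands, and let $\{e_i\}$ be the basis of $\Z^I$. For a wall $h$ of type $i$, put
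$$v_h=(x_h,\,e_i,\,0),\qquad \alpha_h=(-u\,\xi_h,\,2e_i^*,\,-1),\qquad r_h(z)=z-\alpha_h(z)v_h .$$
If $h'$ has type $j$, then
\begin{equation}\label{cartan}
\alpha_h(v_{h'})=2\delta_{ij}-uK(h,h').
\end{equation}
Thus $r_h$ is a reflection with entries in $\Z[u]$, and $\rho(g)r_h\rho(g)^{-1}=r_{gh}$. From now on $K$ is admissible. By (K1), the reflections of crossing walls commute.

Given $a,b\in\Omega$, partially order the walls separating them by strict inclusion of the half-spaces that contain $a$. Let $R(a,b)$ be the product of their reflections, written from left to right in any order extending this one. Incomparable walls cross, so the choice of order does not matter. Fix a point $o\in\Omega$.

\begin{lemma}\label{family}
The formula $\rho_u(g)=R(o,go)\rho(g)$ defines a homomorphism from $G$ to $\GL(U\otimes\Z[u])$.
\end{lemma}

\noindent{\bf Proof.} By equivariance it suffices to show that $R(a,b)R(b,c)=R(a,c)$. Let ${\cal H}_a$ be the set of walls separating $a$ from both $b$ and $c$, and let $R_a$ be the product of their reflections, ordered away from $a$. Define ${\cal H}_b,{\cal H}_c,R_b,R_c$ in the same way.

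The walls separating $a$ from $b$ are those of ${\cal H}_a\sqcup{\cal H}_b$. No wall of ${\cal H}_b$ precedes a wall of ${\cal H}_a$, since the $a$-side of the former contains $c$ and the $a$-side of the latter does not. Hence $R(a,b)=R_aR_b^{-1}$. Likewise $R(b,c)=R_bR_c^{-1}$ and $R(a,c)=R_aR_c^{-1}$. \qed

\section{Convexity considerations: specializing $u$.}\label{convexity}

Let $p=(0,0,1)\in U$. We show that for $u\geq6$ the orbit of $p$ stays in the convex cone spanned by $p$ and the $v_h$. Vinberg's theorem does not apply directly, because off-diagonal entries of (\ref{cartan}) may be positive. They are at most $2$, however, and this is enough.

\begin{theorem}\label{growth}
Let $K$ be admissible and let $u\geq 6$ be real. If $n$ walls of type $i$ separate $o$ from $go$, then the $e_i$-coordinate of $\rho_u(g)p$ is at least $2^n-1$.
\end{theorem}

\noindent{\bf Proof.} Write $R(o,go)=r_{h_N}\cdots r_{h_1}$, so that the walls are numbered starting from $go$. Then $r_{h_j}\cdots r_{h_1}p=p+\sum_{l\leq j}y_lv_{h_l}$, where by (\ref{cartan})
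$$y_j=1+u\sum_{l<j}K(h_j,h_l)\,y_l-2\sum_{l<j,\ h_l\sim h_j}y_l .$$
Here $\sim$ denotes equality of type. We claim that $y_j\geq1$, and that $y_j\geq 2y_l$ whenever $l<j$ and $K(h_j,h_l)>0$.

Assume this for all indices below $j$. Let $M$ be the largest $y_l$ with $l<j$ and $K(h_j,h_l)>0$, or $M=0$ if there is no such $l$. If a chain as in (K2) joins two of our walls, then all its members separate $o$ from $go$, and they occur in order. Therefore the terms of the last sum at least double at each step. Its final term is at most $M$, by the chain joining that wall to $h_j$. So the last sum is at most $2M$. Since $K$ takes non-negative integer values,
$$y_j\geq 1+uM-4M\geq 1+2M .$$
This proves the claim.

The $e_i$-coordinate of $\rho_u(g)p=R(o,go)p$ is the sum of the $y_j$ over the walls of type $i$. These numbers are at least $1$ and at least double at each step. \qed

\begin{corollary}\label{tree}
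Let $G$ be the fundamental group of a finite graph of groups. Suppose that the vertex groups have property (U), and that all vertex and edge groups are virtual retracts of $G$. Then $G$ has property (U).
\end{corollary}

\noindent{\bf Proof.} Subdivide each edge of the Bass--Serre tree once. Take the vertices as $\Omega$ and the edges as walls; no two walls cross. For an edge $h^i$, let $f_i$ be given by Lemma \ref{coefficient}(2), where $C$ is the stabilizer of $h^i$ and $H$ is the stabilizer of its original endpoint. Put every $\epsilon_{ij}$ equal to $1$. Two adjacent edges of the same type meet at an original vertex and differ by an element of its stabilizer. So $K$ is positive on all pairs of distinct adjacent edges, and is therefore admissible.

If $g$ acts hyperbolically on the tree, then the powers of $\rho_6(g)$ grow exponentially by Theorem \ref{growth}, so $\rho_6(g)$ is not unipotent. To deal with elliptic elements, add to $\rho_6$ one representation from Lemma \ref{coefficient}(1) for each vertex group. \qed

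\section{Convex subcomplexes and tracks.}\label{complex}

From now on $A$ has XXL type. Let $W$ be its Coxeter group, obtained by adding the relations $s^2=1$. The {\em Davis complex} $\Sigma$ has vertex set $W$ and an edge labelled $s$ joining $w$ to $ws$. It has a $2m_{st}$-gon for each coset $w\langle s,t\rangle$ with $m_{st}<\infty$. It is simply connected. We use two known facts.

\begin{itemize}
\item[(W1)] (Tits; see \cite[Thm 3.4.2]{Da}.) Any word in $S$ can be changed into any reduced word for the same element of $W$ by deleting subwords $ss$ and applying the Artin relations.
\item[(W2)] The group $W$ is hyperbolic (Moussong; see \cite[Ch.\ 12]{Da}) and virtually compact special \cite{HW2}. So it has a torsion-free normal subgroup $W_0$ of finite index, all of whose quasiconvex subgroups are separable virtual retracts of $W_0$ \cite{HW1}. Double cosets of quasiconvex subgroups of $W$ are closed in the profinite topology \cite{Mi}.
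\end{itemize}

The group $W_0$ acts freely on $\Sigma$. The Tits representation of $W$ is faithful and has entries in the ring of integers of a number field. We take $W_0$ inside its congruence subgroup of level $3$, so that no element of $W_0$ sends a root to its negative. The edges of $\Sigma/W_0$ can then be directed so that opposite edges of each polygon are parallel.

Let $Y$ be a connected polygonal complex with a combinatorial immersion into $\Sigma$ or $\Sigma/W_0$. Its edges inherit labels. An {\em arc} is an edge path of length at least two labelled $stst\cdots$, where $m_{st}<\infty$. We call $Y$ {\em $k$-convex} if every arc of length $k+1$ runs along a polygon of $Y$. Since $Y$ is immersed, an arc runs along a polygon of $Y$ as soon as two consecutive edges of it do.

\begin{lemma}\label{local}
If $Y\to\Sigma$ is $4$-convex, then it is an embedding, and its image contains every geodesic edge path between two of its vertices.
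\end{lemma}

\noindent{\bf Proof.} Each move in (W1) can be performed on a path in $Y$ without moving its endpoints. For deletions this is because $Y$ is immersed, and for the Artin relations it is because $m_{st}\geq5$. So any geodesic between the images of two vertices lifts to a path between those vertices. This gives injectivity on vertices, and the rest follows. \qed

\medskip
In particular, a non-empty intersection of $2$-convex subcomplexes is connected, and hence $2$-convex. A single polygon is $2$-convex. So if $B$ is $2$-convex and $D$ is a polygon not in $B$, then $D\cap B$ is empty or is a path with at most two edges. When it has two edges we call it a {\em corner} of $B$.

Let $B^+$ be the union of $B$, the edges that meet $B$, and the polygons that share an edge with $B$. The new edges meeting $B$ are called {\em spokes}, and their outer ends are {\em tips}. The boundary of a new polygon $D$ consists of its {\em base} $D\cap B$, two spokes, and an {\em outer path} with at least six edges. The first and last edges of the outer path are the {\em shoulders} of $D$.

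\begin{lemma}\label{layer}
If $B$ is $2$-convex, then so is $B^+$. Distinct spokes have distinct tips, and the interior vertices of outer paths have valence two in $B^+$. Each corner of $B^+$ consists either of two spokes or of two shoulders at a common tip.
\end{lemma}

\noindent{\bf Proof.} Build a complex $Y$ abstractly. Attach the spokes to $B$, each with its own tip. Then attach a copy of each new polygon along its base and its two spokes. Distinct polygons on one spoke give shoulders with distinct labels, so $Y\to\Sigma$ is an immersion, with image $B^+$.

Consider an arc in $Y$ that does not run along a polygon of $Y$. It contains no edge of $B$. It does not pass through an interior vertex of an outer path, nor from a spoke to a shoulder. So it consists of two spokes or of two shoulders. Thus $Y$ is $2$-convex, and it embeds by Lemma \ref{local}. \qed

\medskip
We write $B^{(0)}=B$ and $B^{(k+1)}=(B^{(k)})^+$. These complexes exhaust $\Sigma$. The cells of $B^{(k)}$ not in $B^{(k-1)}$ form the {\em $k$-th layer}.

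We now construct the trees along which $\Sigma$ will be cut. Form a graph whose vertices {\em of the first kind} are the pairs $(w;s)$, and whose vertices {\em of the second kind} are the pairs $(w;\{s,t\})$ with $m_{st}<\infty$. Join $(w;s)$ to $(wt;\{s,t\})$ by an edge labelled $t$. Projection to the first coordinate immerses this graph in $\Sigma$. A {\em track} is a component $T$ of the graph.

A track has no arc of length three. Indeed, the middle edge of such an arc would join some $(w;s)$ to $(wt;\{s,t\})$. The arc would then have labels $s$ and $t$, but there is no edge labelled $s$ at $(w;s)$. So $T$ embeds in $\Sigma$ as a $2$-convex tree. We keep the markings of its vertices as part of its structure. A track is determined by any one marked vertex, so $\Stab_W(T)$ acts cocompactly on $T$ and is quasiconvex.

Each cell which meets $T$ without lying in it receives a sign:
\begin{itemize}
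\item At $(w;s)$, the edge labelled $s$ and the polygons containing it are positive.
\item At $(w;\{s,t\})$, the polygon labelled $\{s,t\}$ is positive.
\item All other such cells are negative.
\end{itemize}
These rules agree at the two ends of each edge of $T$. They also give an edge outside $T$ the same sign as the polygons containing it. Since $\Sigma$ is simply connected and $T$ is connected, no component of $\Sigma-T$ contains cells of both signs. Let $\Sigma^\pm(T)$ be the union of $T$ with the components of the given sign. These {\em sides} of $T$ are $2$-convex, because an arc of length three has an edge outside $T$.

Write $T(w,s)$ for the track through $(w;s)$. We say that $T(w,s)$ {\em borders} a subcomplex $B$ if $w\in B$ and the edge labelled $s$ at $w$ is not in $B$.

\begin{lemma}\label{border}
Let $B$ be $2$-convex. If $T$ borders $B^{(2)}$, then $B\subset\Sigma^-(T)-T$. Every vertex outside $B^{(2)}$ lies outside $\Sigma^-(T)$ for some such $T$.
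\end{lemma}

\noindent{\bf Proof.} Let $T=T(w,s)$. We check that no positive cell lies in $B^{(2)}$, working outwards from $w$ in the subtree $T\cap B^{(2)}$. Suppose that the positive edge at some vertex of the first kind is not in $B^{(2)}$. Then no positive polygon $D$ at this vertex is in $B^{(2)}$. If both edges of $D\cap T$ lie in $B^{(2)}$, then the next edge of $D$ does not, by $2$-convexity. That edge is the positive edge at the next vertex of the first kind, so the induction continues.

It follows that $B^{(2)}\subset\Sigma^-(T)$. Every edge of $T$ lies on a positive polygon, so $T$ has no edge in $B^{(1)}$. As $w\notin B$, the track $T$ misses $B$.

Given a vertex $z\notin B^{(2)}$, take a shortest path from $z$ to $B^{(2)}$. Say it arrives at $w$ along an edge labelled $s$. This edge is positive for $T=T(w,s)$. So $z\notin\Sigma^-(T)$, by Lemma \ref{local}. \qed

\begin{lemma}\label{orientation}
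For each track $T$, the edges of $\Sigma$ can be directed $\Stab_W(T)$-invariantly so that the boundary of each polygon consists of two directed paths from one vertex to the opposite vertex.
\end{lemma}

\noindent{\bf Proof.} Direct the edges of $T$ from the first kind to the second. The middle vertex of a corner of $T$ is then a source if the corner belongs to a negative polygon, and a sink if it belongs to a positive one. We treat the negative side. The positive side is the same with all arrows reversed.

Suppose that $T^{(k)}$ has been directed so that the middle vertex of each corner on the negative side is a source. Direct the new spokes towards their tips. For a new polygon, the path formed by its base and spokes has a single source, lying in the base, and no interior sink. Direct the whole polygon away from that source. Each shoulder is among the first four edges from the source, so it points away from its tip. By Lemma \ref{layer}, the hypothesis on corners holds for $T^{(k+1)}$. No choices were made, so the result is invariant. \qed

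\medskip
Finally, let $\cal T$ be a family of pairwise disjoint tracks. Each open cell of $\Sigma$ selects a side of each $T\in\cal T$, with the convention that the cells of $T$ select $\Sigma^-(T)$. The intersection of the selected sides is the {\em region} of the cell. Regions are $2$-convex, and each member of $\cal T$ lies in two of them. Thus $\Sigma$ is a tree of spaces, with the regions as vertex spaces and the tracks as edge spaces.

\section{Virtual retractions.}\label{retractions}

Let $Y$ be immersed in $\Sigma$ or $\Sigma/W_0$. Its {\em Salvetti complex} $\Sal(Y)$ has the same vertices as $Y$. Over each edge of $Y$ it has two directed edges, one in each direction. For each polygon and each vertex of that polygon it has a $2$-cell, bounded by the two directed paths from that vertex to the opposite one. The group $W$ acts freely on $\Sal(\Sigma)$, and the quotient is the presentation complex of $A$. So $P=\pi_1\Sal(\Sigma)$ is the kernel of $A\to W$, and for $W'\leq W_0$ the group $\pi_1\Sal(\Sigma/W')$ is the preimage of $W'$ in $A$.

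A {\em cocycle} on $Y$ assigns an element of a group $\Lambda$ to each directed edge of $\Sal(Y)$, subject to the relations given by the $2$-cells. Number the vertices of a $2m$-gon cyclically, and let edge $i$ join vertices $i$ and $i+1$. Write $x_i$ and $y_i$ for its forward and backward values. The relations are
\begin{equation}\label{relation}
x_ix_{i+1}\cdots x_{i+m-1}=y_{i-1}y_{i-2}\cdots y_{i-m}\qquad(i\in\Z/2m).
\end{equation}
A cocycle defines a homomorphism $\pi_1\Sal(Y)\to\Lambda$. A choice of maximal tree gives a {\em tautological} cocycle, which defines the identity map of $\pi_1\Sal(Y)$.

The {\em meridian} of edge $i$ is the conjugacy class of $x_iy_i$. An edge is {\em active} if its meridian is non-trivial, and {\em loaded} if its two values are not both trivial. A cocycle with no active edges is called {\em flat}. This is the same thing as an ordinary $1$-cocycle on $Y$.

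\begin{lemma}\label{polygon}
On a $2m$-gon with $m\geq5$, the following hold.
\begin{enumerate}
\item In any cocycle, opposite edges have the same meridian.
\item Values on two opposite edges with the same meridian extend to a cocycle with no other active edge.
\item Values on one edge extend to a cocycle in which only that edge and its opposite can be loaded.
\item Values on at most four consecutive edges extend to a cocycle taking values in the subgroup they generate.
\item Values on edges $0$ and $1$ extend to a cocycle in which only the edges $0,1,3,m,m+1,m+3$ can be loaded.
\end{enumerate}
\end{lemma}

\noindent{\bf Proof.} Put $h=x_1\cdots x_{m-1}$ and $g=y_{-1}\cdots y_{1-m}$. The relations for $i=0,1$ read
\begin{equation}\label{two}
x_0h=gy_m,\qquad hx_m=y_0g .
\end{equation}
They give $x_0y_0g=gy_mx_m$, which proves (1).

If no edge other than $0$ and $m$ is active, then all the relations (\ref{relation}) reduce to (\ref{two}). For (2), choose $g$ with $x_0y_0g=gy_mx_m$ and put $h=x_0^{-1}gy_m$. For (3), put $x_m=y_0$ and $y_m=x_0$, and make all other values trivial.

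For (4) and (5), choose a residue $j$ modulo $m$ that is not among the prescribed edges; in (5) take $j=3$. Make the values periodic of period $m$, and trivial on the remaining residues. Choose $x_j$ and $y_j$ so that $x_0\cdots x_{m-1}=1$ and $y_{m-1}\cdots y_0=1$. Both sides of (\ref{relation}) are then trivial for every $i$. \qed

\begin{lemma}\label{intersection}
Let $B$ and $C$ be $2$-convex subcomplexes containing the base vertex. Then $\pi_1\Sal(B)$ injects into $P$, and
$$\pi_1\Sal(B)\cap\pi_1\Sal(C)=\pi_1\Sal(B\cap C).$$
\end{lemma}

\noindent{\bf Proof.} Suppose that a cocycle on $B$ takes values in a subgroup $\Lambda'$ on $B\cap C$. We claim that it extends to $B^+$ with values in $\Lambda'$ on $B^+\cap C$.

Call a new polygon $D$ {\em exceptional} if it is not in $C$ but has an outer edge in $C$. Since $B^+\cap C$ is connected, the path $D\cap C$ then contains a tip. The spoke at this tip lies in $C$. Indeed, a path in $B^+\cap C$ from the tip to $B$ either uses the spoke or traverses a whole outer path. In the second case $C$ contains the corresponding polygon, and with it the spoke. Thus $D\cap C$ consists of one spoke and one shoulder.

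Two exceptional polygons cannot share a spoke that is not in $C$. If they did, their bases would form a path of length at most four, without backtracking, between vertices of $C$. This path is geodesic by (W1), so it would lie in $C$. But the base of an exceptional polygon is not in $C$.

Now give trivial values to the spokes in $C$, and to the shoulders of exceptional polygons that lie in $C$. Extend over the exceptional polygons by Lemma \ref{polygon}(4). This assigns values to their other spokes, without conflict. Give trivial values to all remaining spokes, and extend over the remaining polygons by the same lemma. This proves the claim.

Choose a maximal tree in $\Sal(B)$ containing one in $\Sal(B\cap C)$, and apply the claim repeatedly to the tautological cocycle. We obtain a retraction $P\to\pi_1\Sal(B)$ which carries $\pi_1\Sal(C)$ into $\pi_1\Sal(B\cap C)$. The lemma follows. \qed

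\medskip
The next theorem produces retractions from subgroups of finite index in $A$, rather than from $P$.

\begin{theorem}\label{retract}
Let $T$ be a track and let $Q\leq\Stab_{W_0}(T)$ act cocompactly on a $2$-convex subcomplex $B$. Then $\Lambda=\pi_1\Sal(B/Q)$ injects into $A$, and its image is a virtual retract.
\end{theorem}

\noindent{\bf Proof.} It suffices to embed $B/Q$ in a finite cover of $\Sigma/W_0$ and extend the tautological cocycle over that cover. Since $Q$ acts freely, all choices below can be made $Q$-invariantly.

\medskip
\noindent{\em Step 1: moving the active edges apart.} Extend the cocycle over the first three layers as follows. All spokes receive trivial values. A new polygon with no loaded base edge receives trivial values. If it has one loaded base edge, use Lemma \ref{polygon}(3). If it has two, call it {\em doubly loaded} and use Lemma \ref{polygon}(5). Its spokes are the edges $2$ and $2m-1$, and these stay trivial because $m\geq5$.

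The edge opposite a base edge is never a shoulder. So only doubly loaded polygons have loaded shoulders. By Lemma \ref{layer}, a doubly loaded polygon beyond the first layer is based on two shoulders. These belong to two doubly loaded polygons of the previous layer which share a spoke.

We claim that the third layer has no doubly loaded polygon. Otherwise two doubly loaded polygons of the second layer share a spoke, issuing from a vertex $v$. Both bases consist of shoulders, and both end at $v$. So $v$ is an interior vertex of an outer path of the first layer, and it meets only one shoulder. The two polygons therefore share two consecutive edges, which is impossible.

Put $C=B^{(3)}/Q$. The active edges of $C$ are of two sorts. Those in $B^{(2)}/Q$ are {\em saturated}: every polygon of $\Sigma/W_0$ at the image edge lifts to $C$ at that edge. We call the others {\em free}. By the claim, the free edges are pairwise disjoint, each lies on one polygon of $C$, and their endpoints have valence two.

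\medskip
\noindent{\em Step 2: closing up.} Let $\Theta_0$ be the graph with a vertex for each edge of $\Sigma/W_0$ and an edge for each pair of opposite sides of a polygon. Define $\Theta$ in the same way from the active edges of $C$. Then $\Theta\to\Theta_0$ is an immersion of finite graphs. By Lemma \ref{polygon}(1), it is locally bijective at the saturated edges, and the meridian is constant on each component of $\Theta$.

By \cite[\S6]{St}, each component of $\Theta$ embeds in a finite connected cover of a component of $\Theta_0$. Enlarge $C$ accordingly. For each new vertex of these covers, add an edge with two new endpoints. For each new edge of the covers, add a polygon attached only along the two corresponding opposite sides. The result is a compact connected complex $Y$. The description of the free edges shows that $Y\to\Sigma/W_0$ is an immersion.

Give each edge that comes from a new vertex the values of an old edge in the same component. Extend over the new polygons by Lemma \ref{polygon}(2). We obtain a cocycle $c$ on $Y$ whose active edges are all saturated.

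The complex $Y$ is $4$-convex. To see this, take an arc that does not run along a polygon of $Y$. It contains no active edge, since these are saturated. Every new inactive edge has an endpoint of valence two on a new polygon, so it can occur only at an end of the arc. The rest of the arc lies in $C$ and has at most two edges. So the arc has length at most four.

By Lemma \ref{local}, applied to the universal cover of $Y$, the group $\pi_1Y$ is a quasiconvex subgroup of $W_0$. By (W2) there is a subgroup $W'$ of finite index in $W_0$ which retracts onto $\pi_1Y$. By separability we can also arrange that $Y$ embeds in $\Sigma/W'$.

\medskip
\noindent{\em Step 3: extending.} Direct the edges of $C$ by Lemma \ref{orientation}. Opposite edges of a polygon are then parallel. By our choice of $W_0$, we can direct the new active edges so that the two active sides of each new polygon are also parallel.

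Define $c^\flat$ by keeping the value of $c$ on each active edge in its chosen direction, and using the inverse of that value in the other direction. On inactive edges let $c^\flat=c$. Then $c^\flat$ is a flat cocycle. On a polygon of $C$ this follows from the relation (\ref{relation}) at the source. On a new polygon it follows from one of the equations (\ref{two}).

Since $W'$ retracts onto $\pi_1Y$, the cocycle $c^\flat$ extends to a flat cocycle on $\Sigma/W'$. Now restore the values of $c$ on the active edges of $Y$. Every polygon containing such an edge lies in $Y$, so the result is still a cocycle. It extends $c$, as required. \qed

\section{The representation of $A$ is faithful.}\label{faithful}

Choose $W_1\leq W_0$, normal and of finite index in $W$, such that for every track $T$ and every $w\in W_1$:
\begin{itemize}
\item[(a)] If $wT^{(2)}$ meets $T^{(2)}$, then $w\in\Stab_W(T)$.
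\item[(b)] If $T'$ borders $T^{(2)}$, then $wT'$ is disjoint from $T$.
\end{itemize}
This is possible by (W2). Up to the action of $W$ there are finitely many $T$ and $(T,T')$ to consider. For each, the elements of $W$ violating the condition form finitely many double cosets of track stabilizers. None of these contains the identity; for (b) this is Lemma \ref{border}.

The {\em type} of a track is its $W_1$-orbit. There are finitely many types, and distinct tracks of one type are disjoint by (a).

\begin{lemma}\label{pieces}
Let $T$ be a track and let $Q\leq\Stab_{W_1}(T)$ act cocompactly on a $2$-convex subcomplex $B$. Then $\pi_1\Sal(B/Q)$ has property (U).
\end{lemma}

\noindent{\bf Proof.} Say that a track {\em cuts} $B$ if $B$ lies in neither of its sides. We induct on the number of types of tracks that cut $B$.

Suppose first that no track cuts $B$. If $B$ has no polygon, the group is free. Otherwise let $D\subset B$ be a polygon labelled $\{s,t\}$, and let $w$ be any vertex of $D$. Then $B$ lies in the positive side of the track through $(w;\{s,t\})$. So the only edges of $B$ at $w$ are those of $D$. Hence $B=D$ and $Q$ is trivial. The group is then the pure dihedral Artin group $F_{m_{st}-1}\times\Z$. In both cases it has property (U).

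Now suppose that some track cuts $B$, and let $\cal T$ be the family of tracks of its type. The non-empty intersections of $B$ with the regions and tracks of $\cal T$ are $2$-convex. They make $B$ a $Q$-invariant tree of spaces. They form a locally finite family, so their stabilizers in $Q$ act cocompactly on them. By Theorem \ref{retract}, the group $\pi_1\Sal(B/Q)$ is therefore the fundamental group of a finite graph of groups whose vertex and edge groups are virtual retracts. Each vertex space is cut by fewer types than $B$ is. The result follows by induction and Corollary \ref{tree}. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{main}.} Let $A_1$ be the preimage of $W_1$ in $A$, and let $X$ be the universal cover of $\Sal(\Sigma)$. By a {\em lift} of a subcomplex $B\subset\Sigma$ we mean a component of the preimage of $\Sal(B)$ in $X$.

A family of disjoint tracks makes $X$ a tree of spaces. The vertices of this tree are the lifts of regions, and its edges are the lifts of tracks. Each open cell of $X$ determines a vertex, namely the lift of its region that contains it. Every vertex arises in this way. So each lift of a track partitions the set $\Omega$ of open cells of $X$ in two, and the partition does not depend on the family used. Taking all lifts of all tracks, we obtain a wall system for $A_1$. Its types are the types of tracks.

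Call two distinct types {\em remote} if every track of the one is disjoint from every track of the other. Put $\epsilon_{ij}=1$ if $i$ and $j$ are remote, and $\epsilon_{ij}=0$ otherwise.

Let $h^i$ be a lift of a track $T$ of type $i$, and take a base vertex $x\in h^i$. With $Q=\Stab_{W_1}(T)$, put
$$C_i=\pi_1\Sal(T/Q)=\Stab_{A_1}(h^i),\qquad H_i=\pi_1\Sal(T^{(2)}/Q).$$
Both groups are virtual retracts of $A_1$ by Theorem \ref{retract}, and $H_i$ has property (U) by Lemma \ref{pieces}. Let $f_i$ be the coefficient given by Lemma \ref{coefficient}(2), and define $K$ by (\ref{kernel}).

\medskip
\noindent{\em Claim. Let $x'$ be a vertex of $X$ which is not separated from $x$ by any wall of a type remote from $i$. Then $x'$ lies over $T^{(2)}$. If moreover $x'=gx$ with $g\in P$, then $g\in H_i$.}

\medskip
For each type $j$ remote from $i$, let $R_j$ be the region containing $T$ for the tracks of type $j$. By hypothesis, $x$ and $x'$ lie in the same lift of $R_j$. By (b), every track bordering $T^{(2)}$ has a type remote from $i$. So Lemma \ref{border} gives $\bigcap_jR_j\subset T^{(2)}$, which proves the first assertion. For the second, Lemma \ref{intersection} gives
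$$g\in\bigcap_j\pi_1\Sal(R_j)=\pi_1\Sal\Big(\bigcap_jR_j\Big)\leq\pi_1\Sal(T^{(2)})\leq H_i .$$
This proves the claim.

\medskip
We now check that $K$ is admissible. Distinct walls of the same type, or of remote types, are distinct edges of a common tree. They are therefore nested, and (K1) follows.

For (K2), let $h'\neq h^i$ be a wall of type $i$, lying over a track $T'$. Suppose that some wall $h''$ of a type remote from $i$ separates $x$ from the vertices of $h'$. In the tree defined by these two types, $h''$ lies between $h^i$ and $h'$. So $h^i,h'',h'$ is a chain as required.

If there is no such wall, the claim shows that $T'$ meets $T^{(2)}$. Hence $T'=T$ by (a), and $h'=gh^i$ for some $g\in P$. The claim, applied to $x'=gx$, gives $g\in H_i-C_i$. Thus $K(h',h^i)=f_i(g^{-1})>0$, and $h^i,h'$ is a chain. By invariance, (K2) holds for all pairs of walls of type $i$.

Fix a type $i$, and form $\rho_u$ with $o=x$. Consider the direct sum of three integral representations of $A_1$:
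\begin{enumerate}
\item the specialization $\rho_6$;
\item the Tits representation of $W$, after restriction of scalars;
\item a representation injective on $H_i$, from Lemma \ref{coefficient}(1).
\end{enumerate}
Let $g$ lie in the kernel of the sum. By Theorem \ref{growth}, no wall separates $x$ from $gx$. By the second summand, $g\in P$. The claim gives $g\in H_i$, and then $g=1$ by the third summand.

Inducing gives a faithful integral representation of $A$. Adding its determinant as a further summand puts the image in $\SL(n,\Z)$. \qed

\section{Zariski denseness.}\label{zariski}

\noindent{\bf Proof of Corollary \ref{thin}.} By \cite{Ha}, the group $A$ is torsion-free and acylindrically hyperbolic. So no subgroup of finite index has a non-trivial solvable normal subgroup, or is a direct product of two infinite groups \cite{Os}.

Embed $A$ in $\SL(n,\Z)$. Let $\bf G$ be the quotient of the identity component of its Zariski closure by the solvable radical. This is a semisimple group defined over $\bf Q$. A subgroup $A'$ of finite index in $A$ maps into an arithmetic lattice of ${\bf G}(\R)$, with Zariski dense image. The kernel is solvable and normal, hence trivial.

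Suppose that the image had finite index. Then $A'$ would be a lattice, and it would be irreducible because it is not virtually a product. Since $A'$ maps onto $\Z$, the normal subgroup theorem of Margulis \cite{Ma} forces the real rank to be one. In a lattice of rank one, the centralizer of an element of infinite order is virtually nilpotent. But some label is finite, so $A'$ contains $F_2\times\Z$, by Lemma \ref{intersection} applied to a polygon. This is a contradiction. \qed

\medskip
\noindent{\bf Remark.} The essential use of the bound $m_{st}\geq5$ is Lemma \ref{polygon}(4). A polygon attached at a corner has four prescribed edges, and a fifth pair of opposite edges is needed to absorb their product. We make no claim about smaller labels. The dimension $n$ depends on the finite covers supplied by (W2), and we have not identified the group $\bf G$.

\end{document}
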